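\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\def\Z{\mathbb Z}
\def\P{\mathbf P}
\def\E{\mathbf E}
\def\one{\mathbf 1}
\def\eps{\varepsilon}
\def\lr{\leftrightarrow}

\begin{document}

\title{Forest fires ignited at infinity: a homogeneous model with a unique
solution, and non-existence on $\Z^d$ for almost constant rates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The edges of an infinite graph open at the rings of independent Poisson
clocks, and every cluster that becomes infinite is destroyed at once.
Aldous asked whether such a dynamics exists.

We solve the problem on the integers with rates $|x-y|^{-2}$: almost surely
there is exactly one evolution, and it has infinitely many fires of
positive density, at deterministic times. On $\Z^d$, $d\ge3$, we show that
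an arbitrarily small stationary perturbation of the rates, or of the empty
initial state, can leave no evolution at all, whereas deleting a suitable
set of edges of density zero leaves exactly one. We prove corresponding
results for frozen percolation. The unperturbed problem on $\Z^d$ remains
open.
\end{abstract}

\section{Introduction}

Let $(V,E)$ be a countable graph in which each edge $e$ carries an
independent Poisson clock of rate $\rho_e$. We assume that the rates at
each vertex have a finite sum. If the rates are random, the clocks are
independent given the rates. An edge is in state $1$ (`open') or $0$
(`closed'). A \emph{cluster} is a connected component of the graph of open
edges. The initial configuration $\xi$ is empty unless we say otherwise.

Given the rings, a \emph{solution of the forest-fire model} is a family of
c\`adl\`ag functions $X_e:[0,\infty)\to\{0,1\}$, with $X(0)=\xi$, such that
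for all $e$ and all $t>0$:
\begin{enumerate}[(i)]
\item if $X_e(t^-)=0$, then $X_e(t)=1$ exactly when $e$ rings at time $t$;
\item if $X_e(t^-)=1$, then $X_e(t)=0$ exactly when $e$ belongs to an
infinite cluster of $X(t^-)$.
\end{enumerate}
One may think of a permanent source of fire at infinity, which consumes
whatever gets connected to it.

In \emph{frozen percolation} infinite clusters stay in place and stop
growing. Here $X$ is a solution if $X_e(t)=1$ holds exactly when either
$\xi_e=1$, or the first ring $\tau_e$ of $e$ is at most $t$ and both
endpoints of $e$ are in finite clusters of $X(\tau_e^-)$. In both models
the notion of solution is pathwise: we do not require measurability,
adaptedness or invariance.

Since the rules refer to infinite clusters, it is not clear that a solution
exists, or that the clocks determine it. These questions go back to Aldous
\cite{aldous}. Van den Berg and T\'oth \cite{bt} constructed a solution on
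the half-line, with rates tending to infinity, and asked about its
uniqueness. We give a translation invariant model for which both questions
have a positive answer (Theorem 1). We then show that on $\Z^d$ the answer
to the existence question can be forced either way by small changes of the
model (Theorems 2 and 3). We do not decide it for $\Z^d$, $d\ge 3$, with
constant rates and empty initial state.

Section 2 contains the results on static percolation that we need. The
theorems are stated in Section 3, where we also discuss earlier work, and
are proved in Sections 4--6. Distances and diameters in $\Z^d$ always refer
to the maximum norm.

\section{Properties of static systems}

We first describe what is left after one fire.

\begin{lemma}\label{removal}
Let the edges of a countable graph be open independently, with
probabilities $p_e$, and let $B$ be the set of vertices in infinite
clusters. Given $B$, the edges with no endpoint in $B$ are open
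independently, with probabilities $p_e$.
\end{lemma}

\begin{proof}
Take finite sets $V_m\uparrow V$, and let $B^m$ be the union of the
clusters that meet $V\setminus V_m$. Then $B^m\downarrow B$. The event
$\{B^m=S\}$ depends only on edges with an endpoint in $S$. Let
$W_0\subset W$ be finite sets of vertices, and let $A$ be an event that
depends only on edges with both endpoints in $W\setminus W_0$. Summing over
$S$ gives
\[
\P(B^m\cap W=W_0,\ A)=\P(B^m\cap W=W_0)\,\P(A).
\]
Now let $m\to\infty$.
\end{proof}

Thus repeated fires produce independent percolation in a random
environment. We have no quantitative control of the correlations in this
environment, so we need a version of the discontinuity theorem of Aizenman
and Newman \cite{an} that uses only ergodicity.

\begin{proposition}\label{gap}
Let $w=(w(x))_{x\in\Z}$ and $p=(p_{xy})_{x<y}$ be random, with
$0\le w(x)\le\sqrt b$ for a constant $b$, and
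\[
p_{xy}\le 1-\exp\Big(-\frac{w(x)w(y)}{(x-y)^2}\Big).
\]
Given $(w,p)$, let $\omega$ be a configuration in which the edges $\{x,y\}$
are open independently with probabilities $p_{xy}$. Suppose that
$(w,p,\omega)$ is stationary and ergodic. Then
\[
\P(0\lr\infty)=0\qquad\text{or}\qquad \E\big(w(0);\,0\lr\infty\big)\ge1.
\]
\end{proposition}

The crossings and bridges in the proof are taken from the treatment of the
homogeneous case by Duminil-Copin, Garban and Tassion \cite{dgt}. What we
add is the averaging over good points in (\ref{main}), which replaces
translation invariance of the edge probabilities.

\begin{proof}
Suppose that $\E(w(0);0\lr\infty)<1$. Write $P$ for the conditional law
given $(w,p)$. Let $N_x=[x-R,x+R]$, and let $A_x$ be the event that the
cluster of $x$ leaves $N_x$. We can fix $R$, $\eta>0$ and $m<1$ such that
$h(x):=w(x)(P(A_x)+\eta)$ has expectation less than $m$. Next fix an
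integer $M$ so large that, with $C=8M$,
\begin{equation}\label{choiceM}
e^{-18b-2}\,C^{-m^2}\ge 2/M .
\end{equation}
Call $v\in\Z$ \emph{good} if $\sum_{u=1}^n h(v-u)\le mn$ and
$\sum_{u=1}^n h(v+u)\le mn$ for all $n\ge K_0$. Using the ergodic theorem,
choose the integer $K_0>2R$ so large that $\P(0\text{ is good})\ge3/4$ and
\begin{equation}\label{choiceK}
\frac{(2R+1)^2\,b}{(K_0-2R)^2}\le\eta^2,\qquad
\frac{b\,(18b+1+\log C)}{K_0^2}\le\frac12 .
\end{equation}
Put $K_n=C^nK_0$ and $\delta=\min(e^{-bK_0},M^{-2})$. Define
\[
g_0(z)=\one_{\{z\text{ is good}\}},\qquad
g_{n+1}(z)=\frac1M\sum_{i=0}^{M-1}g_n(z+8iK_n).
\]
Then $0\le g_n\le1$ and $\E g_n(z)\ge3/4$. By induction, $g_n(z)>0$ implies
that $[z,z+K_n]$ contains a good point.

Let $F(z,K)$ be the event that no open path with edges of length at most
$K$ joins $(-\infty,z-3K)$ to $(z+3K,\infty)$. This event is decreasing,
and depends only on the edges of length at most $K$ with an endpoint in
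$[z-3K,z+3K]$. We claim that for all $n$ and $z$,
\begin{equation}\label{main}
P\big(F(z,K_n)\big)\ge\delta\,g_n(z).
\end{equation}
For $n=0$ it suffices to close the edges of length at most $K_0$ that pass
over $z+\frac12$, which has probability at least $e^{-bK_0}$. For the
induction step write $K=K_n$, $z_i=z+8iK$ and $I_i=[z_i-3K,z_i+3K]$, where
$0\le i<M$.

Call an edge $\{x,y\}$ a \emph{bridge} if it is open and both $A_x$ and
$A_y$ occur without using it. Let $U_i$ be the event that there is no
bridge $\{x,y\}$ with $K<y-x\le CK$ and $[x,y]\cap I_i\ne\emptyset$. Then
\begin{equation}\label{incl}
U_i\cap F(z_i,K)\subset F(z,CK).
\end{equation}
Indeed, take a self-avoiding open path that violates $F(z,CK)$. If one of
its edges has $[x,y]\cap I_i\neq\emptyset$, then $x$ and $y$ lie in
$[z-2CK,z+2CK]$. They are therefore at distance more than $R$ from both
ends of the path, and the edge is a bridge. On $U_i$ it thus has length at
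most $K$. Some subpath crosses $I_i$ using only such edges, so $F(z_i,K)$
fails.

We now estimate $P(U_i)$. Let $y-x>K$. By (\ref{choiceK}), the probability
that an edge other than $\{x,y\}$ between $N_x$ and $N_y$ is open is at
most $\eta^2$. Once all edges between $N_x$ and $N_y$ are deleted, $A_x$
and $A_y$ depend on disjoint sets of edges. Hence
\[
\pi_{xy}:=P(\{x,y\}\text{ is a bridge})
\le p_{xy}\big(P(A_x)P(A_y)+\eta^2\big)\le\frac{h(x)h(y)}{(y-x)^2}.
\]
Suppose that $g_n(z_i)>0$, and let $v\in[z_i,z_i+K]$ be good. Then
$I_i\subset[v-4K,v+4K]$. Consider the sum of $\pi_{xy}$ over the edges in
the definition of $U_i$. Those with an endpoint in $[v-4K,v+4K]$ contribute
at most $(8K+1)\cdot2b/K\le18b$. The others contribute at most
$\sum_{u,u'\ge1}a_-(u)a_+(u')f(u,u')$, where
\[
a_\pm(u)=h(v\pm u)\one_{\{u>4K\}},\qquad
f(u,u')=\frac{\one_{\{u+u'\le CK\}}}{\max(u+u',K)^2}.
\]
Since $v$ is good, $\sum_{u\le l}a_\pm(u)\le ml$ for every $l\ge1$. Since
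$f$ is non-increasing in each variable, two summations by parts bound the
double sum by $m^2\sum_{u,u'} f(u,u')\le m^2(1+\log C)$. Altogether,
\[
\sum\pi_{xy}\le18b+1+m^2\log C .
\]
Each term is at most $b/K_0^2\le1/2$, so $\sum\pi_{xy}^2\le1$ by
(\ref{choiceK}). Being a bridge is an increasing event. The Harris
inequality, the bound $1-s\ge e^{-s-s^2}$ for $0\le s\le1/2$, and
(\ref{choiceM}) now give $P(U_i)\ge2/M$.

The events $F(z_i,K)$ are independent. By the induction hypothesis we can
intersect them with independent coin tosses to obtain independent events
$F_i$ of probability exactly $\delta g_n(z_i)$. By the Harris inequality,
$P(U_i\cap F_i)\ge(2/M)P(F_i)$. Let $S=\sum_iP(F_i)$, and note that
$S\le\delta M\le1/M$. By (\ref{incl}) and inclusion--exclusion,
\[
P\big(F(z,CK)\big)\ge\frac{2S}M-S^2\ge\frac SM=\delta\,g_{n+1}(z).
\]
This proves (\ref{main}).

Finally, let $K=K_n$. Suppose that $F(-5K,K)$ and $F(5K,K)$ occur, and that
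no open edge longer than $K$ has an endpoint in $[-8K,8K]$. Then no
infinite cluster meets $[-K,K]$. The last of these three decreasing events
has $P$-probability at least $e^{-34b}$. Also
$\E(g_n(-5K)g_n(5K))\ge\frac34+\frac34-1$. Therefore
\[
\P\big(\text{no infinite cluster meets }[-K_n,K_n]\big)
\ge\tfrac12\delta^2e^{-34b}\qquad\text{for all }n.
\]
So with positive probability there is no infinite cluster. By ergodicity
this probability is one.
\end{proof}

In the rest of this section we consider nearest-neighbour Bernoulli bond
percolation on $\Z^d$, with critical probability $p_c$. We use the
following standard facts; see \cite[Sections 5.2, 7.2 and 7.4]{grimmett}
for the first three and \cite{timar} for the last.
\begin{enumerate}[(F1)]
\item For $p<p_c$ there is $c>0$ such that the origin is joined to distance
$n$ with probability at most $e^{-cn}$.
\item For $d\ge3$ and $p>p_c$, the slab $\Z^2\times[0,n]^{d-2}$ almost
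surely contains an infinite cluster if $n$ is large enough \cite{gm}.
\item For $d\ge 3$ and $p>p_c$, with probability tending to $1$ as
$n\to\infty$, the configuration in $[-n,n]^d$ has a cluster that joins each
pair of opposite faces, and no other cluster of diameter at least $n/4$.
\item Let $d\ge2$. If $A\subset\Z^d$ is finite and connected, then the
neighbours of $A$ in the infinite component of $\Z^d\setminus A$ form a
$*$-connected set (that is, diagonal steps are allowed). If a box is split
into two connected sets, then the edges between them form a connected set,
when edges on a common unit square are regarded as adjacent.
\end{enumerate}

The next lemma provides a surface that at most one fire can cross in a
short time. For a cube $Q$ of side $w^2$, let $D(x)$ be the distance from
$x\in Q$ to the boundary of $Q$, and let $L=\{x\in Q:w<D(x)\le3w\}$.

\begin{lemma}\label{valve}
For $d\ge3$ and $p>p_c$ there is $\delta>0$ with the following property.
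Let $\omega$ and $\zeta$ be independent Bernoulli configurations on $L$, of
densities $p$ and at most $2\delta$. With probability tending to $1$ as
$w\to\infty$, there is a connected set of edges
$K\subset\omega\setminus\zeta$ that contains an edge of every infinite
self-avoiding path which starts in $\{x\in Q:D(x)>3w\}$ and which, within
$L$, uses only edges of $\omega\cup\zeta$.
\end{lemma}

\begin{proof}
Extend $\omega$ and $\zeta$ to all of $\Z^d$. Call $j\in\Z^d$
\emph{regular} if each box $nj'+[-n,n]^d$ with $|j'-j|\le1$ satisfies the
event in (F3) for $\omega$ and contains no edge of $\zeta$. The range of
dependence of this field does not depend on $n$. Take $n$ large and then
$\delta$ small. By path counting, a given site then lies in a connected set
of irregular sites of diameter at least $l$ with probability at most
$e^{-l}$.

Let $A_0=\{j:nj\in Q,\ D(nj)\ge2w\}$. Let $A$ be the union of $A_0$ and
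those components of irregular sites that contain a site outside $A_0$ and
adjacent to it. With probability tending to $1$, all these components have
diameter less than $w/(4n)$. Assume this, and let $\Sigma$ be the
$*$-connected boundary of $A$ given by (F4). Its sites are regular. For
large $w$, all boxes $nj'+[-n,n]^d$ with $j'$ within distance $1$ of
$\Sigma$ lie in $L$. Let $K$ be the union of their large clusters. If the
indices of two such boxes are nearest neighbours, the large cluster of one
contains a path of diameter at least $n$ in their intersection, so the two
large clusters meet. Hence $K$ is connected.

Take a path as in the statement, and round each of its vertices to $n\Z^d$.
This gives a nearest-neighbour walk of indices from $A_0$ to infinity,
which visits some $j\in\Sigma$. So the path has a piece of diameter at
least $n/2$ in $nj+[-n,n]^d$. This box contains no edge of $\zeta$. Hence
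the piece is open in $\omega$ and belongs to $K$.
\end{proof}

Call a box \emph{$r$-tight} if any two connected sets of its vertices, each
of diameter at least $r$, are joined by an open path in the box. This
property is preserved when edges are opened or $r$ is increased.

\begin{lemma}\label{tight}
For $d\ge2$ there is $T<\infty$ such that, at density $1-e^{-T}$, a box $Q$
with all sides at least $r\ge1$ is $r$-tight with probability at least
$1-|Q|2^{-r}$.
\end{lemma}

\begin{proof}
Suppose that two such sets $A,A'$ are not joined. Remove from $Q$ all
clusters that meet $A$, and let $S$ be the component of the rest that
contains $A'$. Both $S$ and $Q\setminus S$ are connected, and the $l$ edges
between them are closed. By (F4) these edges form a connected set, so they
lie in a sub-box of diameter at most $l$. If $l<r$, the complement of that
sub-box in $Q$ is connected, which forces $S$ or $Q\setminus S$ into the
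sub-box. This is impossible, so $l\ge r$. There are at most $|Q|C_d^{\,l}$
connected sets of $l$ edges in $Q$, for a constant $C_d$. It remains to
choose $T$ with $C_de^{-T}\le1/4$.
\end{proof}

\section{Infinite-volume models}

Newman and Schulman \cite{ns} showed that percolation on $\Z$ with edge
probabilities $1-\exp(-s|x-y|^{-2})$ has an infinite cluster for large $s$.
Let $s_c<\infty$ be the critical value. Our first theorem includes the
homogeneous rates $\rho_{xy}=|x-y|^{-2}$.

\begin{theorem}
Let $V=\Z$ and let $E$ consist of all pairs. Let the rates be stationary
and ergodic, with $\alpha\le(x-y)^2\rho_{xy}\le\beta$ for constants
$0<\alpha\le\beta$. Then the forest-fire model almost surely has exactly
one solution. It has the following properties.
\begin{enumerate}[(a)]
\item $X(t)$ is a measurable function of the rings up to time $t$, and this
function commutes with translations.
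\item There are deterministic times $0=t_0<t_1<t_2<\cdots$, tending to
infinity, such that almost surely $X(t^-)$ has an infinite cluster exactly
when $t\in\{t_1,t_2,\dots\}$.
\item The density $\theta_n$ of the vertices burnt at time $t_n$ is
positive, and for all $n\ge1$,
\[
\sum_{j=1}^n\frac1{\theta_j}\le\beta t_n,\qquad
t_n-t_{n-1}\le\frac{s_c}\alpha .
\]
\end{enumerate}
Frozen percolation also has almost surely exactly one solution, and it
satisfies (a). Clusters freeze at a non-empty, finite or infinite, sequence
of deterministic times $t_n\ge n^2/\beta$. The density frozen at $t_n$ is
at least $(\beta t_n)^{-1/2}$.
\end{theorem}

\begin{theorem}
Consider the nearest-neighbour lattice $\Z^d$, $d\ge3$, and let
$0<\eps<1$. For a suitable choice in each of the following two classes,
almost surely neither the forest-fire model nor frozen percolation has a
solution.
\begin{enumerate}[(a)]
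\item The initial configuration is empty. The rates are stationary and
ergodic, with $1-\eps\le\rho_e\le1$ and $\P(\rho_e\ne1)\le\eps$.
\item All rates equal $1$. The initial configuration is stationary,
ergodic and independent of the clocks, has only finite clusters, and is
dominated by Bernoulli percolation of density $\eps$.
\end{enumerate}
\end{theorem}

\begin{theorem}
For every $d\ge2$ there is a connected spanning subgraph of $\Z^d$, lacking
only $O(R^{d-1})$ of the edges in $[-R,R]^d$, on which both models, with
all rates equal to $1$, almost surely have exactly one solution. The forest
fire has infinitely many fires, at deterministic times. In frozen
percolation an infinite cluster forms at a single deterministic time.
\end{theorem}

\noindent{\bf Remarks:}

\smallskip\noindent(i)
Aldous \cite{aldous} constructed frozen percolation on the binary tree.
Benjamini and Schramm observed that it does not exist on $\Z^2$; see
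\cite[Section 3]{bt}. Non-existence of the planar forest fire, started
empty, follows from van den Berg and Brouwer \cite{bb} together with Kiss,
Manolescu and Sidoravicius \cite{kms}. The reason is that the plane needs a
positive time to recover from a fire, however sparse the fire is. This
obstruction is absent in high dimensions \cite{adks} and on many
non-amenable graphs \cite{ast}. Existence on $\Z^d$, $d\ge3$, is listed as
open in \cite{rst} and, recently, in \cite{rsy}. By Theorem 2, no proof of
existence there can be stable under small stationary perturbations of the
rates. Nor can the dynamics be defined for all sparse stationary initial
states, in any dimension $d\ge3$.

\smallskip\noindent(ii)
On the binary tree the clocks do not determine Aldous's process, as R\'ath,
Swart and Terpai proved \cite{rst}. We know of no earlier translation
invariant example, in either model, in which infinite clusters form and the
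solution is pathwise unique. The solution in Theorem 1 also differs from
the mean-field forest fire \cite{rt}, which burns continuously and stays
critical. By (c), at least half of the first $n$ fires have density at
least $\alpha/(2\beta s_c)$. So the probability that the origin is isolated
keeps jumping by at least this amount, and has no limit as $t\to\infty$.
This is a homogeneous counterpart of `Case 3' in \cite[Section 3]{bt},
where periodic fires come from rates tuned to grow logarithmically.

\smallskip\noindent(iii)
The last step in the proof of Theorem 2 is J\'arai's argument, reported in
\cite[Section 3]{bt}: there can be neither a first fire nor two fires. The
graph in Theorem 3 imitates Case 3 of \cite{bt}, with bottlenecks in place
of nodes. A $\log\log$ correction that produces percolation at the
threshold appears there, and earlier in the work of Chayes and Chayes on
wedges \cite{cc}. Conditional independence given the history of the fires,
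which we obtain from Lemma \ref{removal}, is known for the complete graph
with lightning \cite{rath,cry}.

\smallskip\noindent(iv)
We do not know whether the solution in Theorem 1 is the limit of forest
fires with a vanishing lightning rate, or whether the gaps $t_{n+1}-t_n$
converge.

\section{Proof of Theorem 1}

We begin with a construction that works on any graph. Given deterministic
times $0=t_0<t_1<\cdots$, define configurations $\omega_n(t)$, $t\ge t_n$,
as follows. Let $\omega_0(t)$ consist of the edges that have rung by time
$t$. Let $B_n$ be the set of vertices in infinite clusters of
$\omega_{n-1}(t_n)$. For the forest fire, $\omega_n(t)$ is obtained from
$\omega_{n-1}(t_n)$ by closing the edges that touch $B_n$, and then opening
those that ring in $(t_n,t]$. For frozen percolation, $\omega_n(t)$
consists of the edges that have rung by time $t$ and do not touch
$B_1\cup\dots\cup B_n$. In both cases $\omega_n(t)$ increases with $t$, and
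$\omega_n(t_n)$ has only finite clusters.

\begin{lemma}\label{unique}
Suppose that the sequence $(t_n)$ tends to infinity or ends with the value
$\infty$. Suppose also that almost surely, for each $n$, $\omega_n(t)$ has
only finite clusters for $t_n\le t<t_{n+1}$. Then almost surely there is
exactly one solution. On $[t_n,t_{n+1})$ it equals $\omega_n(t)$, together,
in frozen percolation, with the clusters already frozen.
\end{lemma}

\begin{proof}
Almost surely no clock rings at any $t_n$, and then the process described
obeys the rules. Let $X$ be a solution that agrees with it on $[0,t_n]$.
Edges touching a frozen cluster never change again. On the other edges,
$X(t)\le\omega_n(t)$ for $t\ge t_n$. So no new infinite cluster appears
before $t_{n+1}$. The rules then give $X(t)=\omega_n(t)$ on those edges for
$t<t_{n+1}$, and they determine $X(t_{n+1})$.
\end{proof}

We now choose the times, starting with the forest fire. Suppose that
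$t_1,\dots,t_n$ have been chosen. Let $\ell_n(x)$ be the largest $t_j$,
$j\le n$, with $x\in B_j$, or $0$ if there is none. Given the rates and
$B_1,\dots,B_n$, the edges of $\omega_n(t)$ are independent, and $\{x,y\}$
is open with probability
\begin{equation}\label{ages}
p_{xy}=1-\exp\big(-\rho_{xy}\min\{t-\ell_n(x),\,t-\ell_n(y)\}\big).
\end{equation}
This follows by induction on $n$. Apply Lemma \ref{removal} to the
conditional law of $\omega_{n-1}(t_n)$, and use that, given the rates, the
rings after $t_n$ are independent of the earlier ones.

A minimum is at most the geometric mean. So (\ref{ages}) satisfies the
inequality in Proposition \ref{gap} with
\[
w(x)=\sqrt{\beta\,(t-\ell_n(x))}\le\sqrt{\beta t}.
\]
The clocks can be obtained by time changes from i.i.d.\ Poisson processes
independent of the rates. The product of an ergodic system and an i.i.d.\
system is ergodic, and $(w,p,\omega_n(t))$ is a factor of this product.
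Thus the proposition applies. Writing
$\theta(t)=\P(0\lr\infty\text{ in }\omega_n(t))$, we get
\begin{equation}\label{jump}
\theta(t)=0\qquad\text{or}\qquad\theta(t)\ge(\beta t)^{-1/2}.
\end{equation}

The probability that the cluster of $0$ in $\omega_n(t)$ leaves $[-R,R]$ is
continuous in $t$, because the edges touching $[-R,R]$ have bounded total
rate. These probabilities decrease to $\theta(t)$ as $R\to\infty$. Hence
$\theta$ is upper semicontinuous and, being non-decreasing,
right-continuous. Define
\[
t_{n+1}=\inf\{t\ge t_n:\theta(t)>0\}.
\]
The rings after $t_n$ alone show that $t_{n+1}\le t_n+s_c/\alpha$. By
(\ref{jump}) and right-continuity, $\theta_{n+1}=\theta(t_{n+1})>0$. Since
$\theta(t_n)=0$, it follows that $t_{n+1}>t_n$. By ergodicity $B_{n+1}$
almost surely has density $\theta_{n+1}$. By monotonicity, almost surely
$\omega_n(t)$ has only finite clusters for all $t<t_{n+1}$.

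It remains to show that the times do not accumulate. Apply Proposition
\ref{gap} to $\omega_{j-1}(t_j)$, and then the Cauchy--Schwarz inequality:
\[
1\le\beta\Big(\E\big(\sqrt{t_j-\ell_{j-1}(0)};\ 0\in B_j\big)\Big)^2
\le\beta\,\theta_j\,\E\big(\ell_j(0)-\ell_{j-1}(0)\big).
\]
Divide by $\theta_j$ and sum over $j\le n$. The right-hand side telescopes,
so
\[
n\le\sum_{j=1}^n\frac1{\theta_j}\le\beta\,\E\ell_n(0)\le\beta t_n .
\]
Lemma \ref{unique} now gives existence and uniqueness, and (a)--(c) hold by
construction.

For frozen percolation, (\ref{ages}) is replaced by
$p_{xy}=1-e^{-\rho_{xy}t}$ if neither endpoint lies in
$B_1\cup\dots\cup B_n$, and by $p_{xy}=0$ otherwise. Taking
$w\equiv\sqrt{\beta t}$ gives (\ref{jump}) again. Define $t_{n+1}$ as
before, and stop if it is infinite. We have $t_1\le s_c/\alpha$. For each
finite $t_n$ we get $t_n>t_{n-1}$ and $\theta_n\ge(\beta t_n)^{-1/2}$. The
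sets $B_j$ are now disjoint, so
$1\ge\theta_1+\dots+\theta_n\ge n(\beta t_n)^{-1/2}$. Lemma \ref{unique}
applies again. \qed

\section{Proof of Theorem 2}

We surround every vertex by infinitely many double walls. The outer layers
prevent percolation up to a time $t^*$, but not after it. Each inner layer
lets only one fire through shortly after $t^*$.

Let $t_c=-\log(1-p_c)<1$, and put
\[
t^*=\frac{t_c}{1+\eps/2},\qquad s_k=1+\frac\eps2\Big(1-\frac1k\Big),
\quad k\ge1 .
\]
Then $p_k:=1-e^{-s_kt^*}$ increases strictly to $p_c$, while
$p^+:=1-e^{-(1+\eps)t^*}>p_c$. Take $\delta$ from Lemma \ref{valve} with
$p=p^+$. Choose primes $w_k$, with $w_{k+1}\ge w_k^2$ and
$\sum_k9d/w_k\le\eps$, so large that both of the following have probability
at most $2^{-k}$:
\begin{itemize}
\item the conclusion of Lemma \ref{valve} fails for $w=w_k$;
\item at density $p_k$, a cube of side $w_k^2$ contains an open path of
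diameter at least $w_k$.
\end{itemize}
The second requirement can be met by (F1).

Let $U_k$ be independent and uniform on $(\Z/w_k^2\Z)^d$. Let $D_k(x)$ be
the distance from $x$ to the grid
$\{y:\ y_i\equiv U_{k,i}\bmod w_k^2\text{ for some }i\}$. Since
$\P(D_k(x)\le4w_k)\le9d/w_k$, almost surely every $x$ has $D_k(x)>4w_k$ for
all large $k$. For an edge $e$, let $k$ be the largest index such that
$D_k\le3w_k$ at an endpoint of $e$. Put $\sigma_e=s_k$ if $D_k\le w_k$ at
both endpoints. Otherwise, or if there is no such index, put
$\sigma_e=1+\eps$. The field $\sigma$ is stationary, and
$\P(\sigma_e\ne1+\eps)\le\eps$. It is ergodic because the periods $w_k^2$
are pairwise coprime.

For (a) we use the rates $\sigma_e$. Dividing them by $1+\eps$, which only
changes the unit of time, gives rates as in the statement. For (b) we use
rates $1$ and, given $\sigma$, open the edges at time $0$ independently
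with probabilities $1-e^{-(\sigma_e-1)t^*}\le\eps$. Let $\omega(t)$ consist
of the edges that are open initially or have rung by time $t$. In both
cases, given $\sigma$, the edges of $\omega(t^*)$ are open independently
with probabilities $1-e^{-\sigma_et^*}$, and all rates lie in $[1,2]$. We
claim that almost surely the following hold.
\begin{enumerate}[(1)]
\item $\omega(t^*)$ has only finite clusters.
\item $\omega(t)$ has an infinite cluster for every $t>t^*$.
\item There are finite connected sets $K_k\subset\omega(t^*)$, none of
whose edges rings in $(t^*,t^*+\delta]$, such that each infinite
self-avoiding path in $\omega(t^*+\delta)$ uses an edge of $K_k$ for all
large $k$.
\end{enumerate}

Condition on the grids. Let $Q_k$ be the closed cell of the $k$th grid that
contains the origin. For large $k$ we have $D_j(0)>4w_j$ for all $j\ge k$,
and hence $D_j>3w_j$ throughout $Q_k$ for all $j>k$. So within $Q_k$ we
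have $\sigma=s_k$ on the layer $\{D_k\le w_k\}$ and $\sigma=1+\eps$ on the
layer $\{w_k<D_k\le3w_k\}$. Every fixed vertex lies inside both layers for
all large $k$. Thus (1) and (3) follow from the choice of $w_k$ and the
Borel--Cantelli lemma, with $\zeta$ the set of edges that ring in
$(t^*,t^*+\delta]$.

For (2), note that $\{D_k\le w_k\}$ contains a slab of width $2w_k$, and
that all its edges have $\sigma_e\ge s_k$. At time $t>t^*$ they are open
with probability at least $1-\exp(-s_kt^*-(t-t^*))$. As $k\to\infty$ this
tends to a limit larger than $p_c$. So (F2) gives (2) for rational $t$, and
hence for all $t$.

Fix a realization that satisfies (1)--(3) and in which no two clocks ring
together. Suppose that $X$ is a forest-fire solution. Then $X\le\omega$,
with equality as long as there has been no fire. By (1) there is no fire up
to time $t^*$, so $X(t^*)=\omega(t^*)$. By (2) there is a fire in $(t^*,t]$
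for every $t>t^*$. So there are fires at two times $s<s'$ in
$(t^*,t^*+\delta]$. By (3), for large $k$ each of them burns an edge of
$K_k$. But $K_k$ is finite, connected and open at time $t^*$. The first
time that one of its edges burns, all of them burn, and none reopens by
time $t^*+\delta$. This is a contradiction.

Suppose next that $X$ is a frozen percolation solution. Let $\tau(x)$ be
the infimum of the times at which $x$ is in an infinite cluster, and
suppose that it is finite. A finite cluster stays unchanged for a positive
time, so the cluster of $x$ is infinite in $X(\tau(x))$. An edge that opens
only joins finite clusters, so this cluster is already present in
$X(\tau(x)^-)$, and it never changes again. In particular $\tau$ is
constant on each infinite cluster of $X(t)$. As before, (1) and (2) show
that $X(t^*)=\omega(t^*)$ and that $\tau$ takes two different values $s,s'$
in $(t^*,t^*+\delta]$. By (3), for large $k$ both of the corresponding
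infinite clusters contain $K_k$. So $\tau$ equals both $s$ and $s'$ on the
vertices of $K_k$, which is impossible. \qed

\section{Proof of Theorem 3}

Take $T$ from Lemma \ref{tight}, and put
\[
\kappa=\tfrac13e^{-T},\qquad
m_k=\Big\lceil\frac{\log k+2\log\log k}{\log(1/\kappa)}\Big\rceil .
\]
Then $\kappa^{m_k}$ is of order $1/(k\log^2k)$. Hence $\sum_kq^{m_k}$ is
finite for $q=\kappa$ and infinite for $q>\kappa$.

For each $k\ge k_0$, delete all edges that leave $[-2^k,2^k]^d$, except the
$m_k$ edges from $(2^k,jk^3,0,\dots,0)$ to $(2^k+1,jk^3,0,\dots,0)$,
$1\le j\le m_k$. We call these the \emph{gates of level $k$}. The resulting
graph $G$ is connected and lacks $O(R^{d-1})$ edges of $[-R,R]^d$. No edge
is deleted inside the box
\[
Q_k=(2^k,2^{k+1}]\times[-2^k,2^k]^{d-1}.
\]
Let $H$ consist of the two half-spaces $\{x_1\le0\}$ and $\{x_1\ge1\}$,
joined by a single gate $e_0$ at the origin. Take $k_0$ large. Then the
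neighbourhood of radius $k^3/3$ of a gate of level $k$ lies in
$Q_{k-1}\cup Q_k$ and is a translate of the corresponding neighbourhood of
$e_0$ in $H$. Moreover, all these neighbourhoods are disjoint.

Call a gate \emph{$r$-passable} if it is open and each of its endpoints is
joined to distance $r$ by an open path that avoids the gate. Call level $k$
\emph{passable} if it has a $k^2$-passable gate. Every configuration on $G$
has the following two properties.
\begin{enumerate}[(A)]
\item If infinitely many levels are not passable, all clusters are finite.
\item Suppose that, for all large $k$, level $k$ is passable and $Q_k$ is
$k^2$-tight. Then there is an infinite cluster. Moreover, for large $k$, a
vertex within distance $k^3/4$ of a gate of level $k$ is in an infinite
cluster if and only if it is joined to distance $3k^2$.
\end{enumerate}
For (A), an infinite self-avoiding open path uses a gate of every large
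level, and this gate is passable. For (B), tightness of $Q_k$ joins the
passable gates of levels $k$ and $k+1$, which gives an infinite cluster. A
self-avoiding open path from the given vertex to distance $3k^2$ uses at
most one gate. So it has a piece of diameter at least $k^2$ in $Q_{k-1}$ or
$Q_k$, and tightness joins this piece to the infinite cluster.

\medskip
We next study a local version of the dynamics. Suppose that
$0=t_0<t_1<\dots<t_n$ are given, with gaps larger than $T$. In the
\emph{$r$-process}, edges open when they ring, and at each of the times
$t_1,\dots,t_n$ we close all edges at those vertices that are joined to
distance $3r$. For $t\ge t_n+T$, let $q_{n,r}(t)$ be the probability that
$e_0$ is not $r$-passable at time $t$ in the $r$-process on $H$. This event
depends only on the clocks within distance $4r(n+1)$ of $e_0$. So $q_{n,r}$
is continuous and non-increasing, and tends to $0$ as $t\to\infty$. We
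claim that
\begin{equation}\label{cauchy}
\sup_{t\ge t_n+T}|q_{n,r}(t)-q_{n,r+1}(t)|\le C_n\,r^d\,2^{-r},
\end{equation}
where $C_n$ does not depend on $r$.

Let $L=20r(n+1)$, and let $\eta_j$ be the set of edges that ring in
$(t_j,t_j+T]$. By Lemma \ref{tight}, outside an event of probability at
most $C_nr^d2^{-r}$, the boxes $[1,L]\times[-L,L]^{d-1}$ and
$[1-L,0]\times[-L,L]^{d-1}$ are $r$-tight in each of $\eta_0,\dots,\eta_n$.
Assume this. In a configuration containing some $\eta_j$, every open path
of diameter at least $r$ in one of these boxes is joined to its face
$\{x_2=L\}$. Hence a vertex within distance $L/2$ of the origin is joined
to distance $3r$ if and only if it is joined to distance $3r+3$. Likewise,
$e_0$ is $r$-passable if and only if it is $(r+1)$-passable. Both the
$r$-process and the $(r+1)$-process contain $\eta_{j-1}$ just before $t_j$.
By induction on $j$, after the $j$th fire they agree within distance
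$L/2-j(3r+4)$ of the origin. From time $t_n+T$ on, both contain $\eta_n$.
This proves (\ref{cauchy}).

Therefore $q_{n,r}$ converges uniformly, and exponentially fast in $r$, to
a continuous non-increasing function $q_n$ that tends to $0$ at infinity.
We choose the fire times recursively by
\[
t_{n+1}=\min\{t\ge t_n+T:\ q_n(t)=\kappa\}.
\]
To see that this is well defined and larger than $t_n+T$, note that for
$n\ge1$ the gate $e_0$ is $r$-passable just before $t_n$ with probability
tending to $1-\kappa$. On the tightness event above it is then closed by
the fire at $t_n$. For $n=0$ it is closed initially. In both cases
$q_n(t_n+T)\ge(1-\kappa)e^{-T}>\kappa$.

\medskip
Now define the forest-fire configurations $\omega_n(t)$ on $G$ with these
times, as in Section 4. We show by induction on $n$ that, almost surely,
$\omega_n(t)$ has only finite clusters for $t<t_{n+1}$, and
$\omega_n(t_{n+1})$ satisfies the hypothesis of (B).

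By Lemma \ref{tight} and the Borel--Cantelli lemma, $Q_k$ is $k^2$-tight in
$\eta_n$ for all large $k$. By the induction hypothesis and (B), for all
large $k$ each of the first $n$ fires acts, within distance $k^3/4$ of a
gate of level $k$, by the rule of the $k^2$-process. So for $t\ge t_n$ the
configuration $\omega_n(t)$ agrees with the $k^2$-process within distance
$k^3/4-n(3k^2+1)>k^2+1$ of each such gate. In the $k^2$-processes, the
passability events of the gates of all large levels are independent,
because they depend on disjoint sets of clocks. There, level $k$ fails to
be passable at time $t\ge t_n+T$ with probability
\[
q_{n,k^2}(t)^{m_k}.
\]
If $t<t_{n+1}$, then $q_n(t)>\kappa$ and these probabilities have an
infinite sum. So infinitely many levels are not passable, and (A) applies.
By monotonicity, almost surely all clusters are finite at all times before
$t_{n+1}$. If $t=t_{n+1}$, then $q_{n,k^2}(t)\le\kappa+O(1/k)$. Since
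$m_k=O(\log k)$, the sum is finite, and all large levels are passable. This
completes the induction.

Lemma \ref{unique} now gives exactly one forest-fire solution, and by (B)
it has a fire at each of $t_1,t_2,\dots$.

For frozen percolation the evolution up to $t_1$ is the same. For large
$k$, tightness shows that every connected subset of $Q_k$ of diameter at
least $k^2$ meets $B_1$. Every infinite self-avoiding path in $G$ contains
such a subset, next to a gate of level $k$. So the vertices outside $B_1$
span only finite components, and Lemma \ref{unique} applies with
$t_2=\infty$. \qed

\end{document}
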